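\documentclass[a4paper,11pt,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{lmodern}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Cl}[1]{C^*_{\ell^{#1}}}
\newcommand{\mult}{\mathfrak{m}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\title[The isomorphism problem for exotic group $C^*$-algebras]{The isomorphism problem for the exotic group $C^*$-algebras $C^*_{\ell^p}(\Gamma)$ of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

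\begin{document}

\begin{abstract}
The unitary representations of a discrete group $\Gamma$ with $p$-summable matrix coefficients define a completion $\Cl{p}(\Gamma)$ of the group ring. If $\Gamma$ contains a non-abelian free group, the canonical maps between these completions are known to be non-injective. We prove that for every non-elementary hyperbolic group $\Gamma$, the algebras $\Cl{p}(\Gamma)$, with $2\leq p\leq\infty$, are pairwise non-isomorphic as abstract $C^*$-algebras, even after stabilization. In fact, for $p<q$ there is no unital ${}^*$-homomorphism from $\Cl{p}(\Gamma)$ to $\Cl{q}(\Gamma)$. For free groups, it follows that $\Cl{p}(\F_m)$ and $\Cl{q}(\F_n)$ are isomorphic only if $m=n$ and $p=q$. The result also covers the cocompact lattices in all simple Lie groups with real rank one and finite center, including those with property (T).
\end{abstract}

\maketitle

\section{Introduction and main results} \label{sec:introduction}
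For a non-amenable discrete group $\Gamma$, the universal completion $C^*(\Gamma)$ and the reduced completion $C^*_r(\Gamma)$ of the group ring are different. A completion that lies strictly between the two is called an exotic group $C^*$-algebra. The basic examples were introduced by Brown and Guentner \cite{BG}. For $p\in[2,\infty]$, they completed $\C[\Gamma]$ with respect to the unitary representations whose matrix coefficients on a dense subspace are $p$-summable. The resulting algebras $\Cl{p}(\Gamma)$ are linked by canonical surjections
\begin{equation} \label{eq:chain}
	C^*(\Gamma)=\Cl{\infty}(\Gamma)\twoheadrightarrow \Cl{q}(\Gamma)\twoheadrightarrow \Cl{p}(\Gamma)\twoheadrightarrow \Cl{2}(\Gamma)=C^*_r(\Gamma),
\end{equation}
where $2<p<q<\infty$.

Okayasu \cite{Oka}, and independently Higson and Ozawa, showed that none of these maps is injective if $\Gamma$ is a non-abelian free group $\F_n$. Wiersma extended this to the groups that contain $\F_2$ \cite{Wie}. For simple Lie groups with real rank one, the corresponding question was treated by Samei and Wiersma \cite{SW} and by de Laat and Siebenand \cite{dLS}. Other families of exotic completions can be found in \cite{GM} and \cite{KSSS}.

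These results distinguish norms on the group ring, or equivalently quotients of $C^*(\Gamma)$. They leave open whether the $C^*$-algebras themselves are different, since a $C^*$-algebra may well be isomorphic to a proper quotient of itself. For $\F_n$, the two ends of \eqref{eq:chain} are easy to recognize: only $C^*(\F_n)$ has a character, and only $C^*_r(\F_n)$ is simple. For $2<p<\infty$, however, the algebras $\Cl{p}(\F_n)$ all have a unique tracial state \cite{Oka} and the same $K$-theory \cite{BEW}, and they all fail to be exact or locally reflexive \cite{RW} (see also \cite{PRS}). To our knowledge, no two of them were known to be non-isomorphic.

In this article, we solve the isomorphism problem for these algebras, for free groups and more generally for all hyperbolic groups.

\begin{thm} \label{thm:main}
Let $\Gamma_1$ and $\Gamma_2$ be non-amenable subgroups of hyperbolic groups, and let $p,q\in[2,\infty]$. If $\Cl{p}(\Gamma_1)$ and $\Cl{q}(\Gamma_2)$ are stably isomorphic, then $p=q$. In particular, for every non-elementary hyperbolic group $\Gamma$, the $C^*$-algebras $\Cl{p}(\Gamma)$, with $p\in[2,\infty]$, are pairwise non-isomorphic.
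\end{thm}

The theorem applies to all cocompact lattices in $\mathrm{SO}_0(n,1)$, $\mathrm{SU}(n,1)$, $\mathrm{Sp}(n,1)$ and $\mathrm{F}_{4(-20)}$. It also holds for the variant $\Cl{p+}(\Gamma)$ used in \cite{SW} and \cite{dLS} (see Remark \ref{rem:plus}). We derive it from a stronger statement, according to which no unital ${}^*$-homomorphism can run against the arrows in \eqref{eq:chain}.

\begin{thm} \label{thm:hom}
Let $\Lambda$ be a group containing $\F_2$, let $\Gamma$ be a subgroup of a hyperbolic group, and let $2\leq p<q\leq\infty$. For every $m\geq 1$ and every ${}^*$-homomorphism
\[
	\beta\colon \Cl{p}(\Lambda)\to M_m(\Cl{q}(\Gamma)),
\]
the composition of $\beta$ with the canonical map onto $M_m(C^*_r(\Gamma))$ is zero. In particular, $\beta$ is not unital.
\end{thm}

For free groups, this gives a complete classification.

\begin{cor} \label{cor:free}
Let $m,n\in\{2,3,\ldots,\infty\}$ and $p,q\in[2,\infty]$. There is a unital ${}^*$-homomorphism from $\Cl{p}(\F_m)$ to $\Cl{q}(\F_n)$ if and only if $p\geq q$. The two algebras are isomorphic if and only if $m=n$ and $p=q$.
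\end{cor}

We detect the exponent by means of completely positive contractions into $C^*(\F_k)$, for large $k$. Suppose that such a map on $\Cl{p}(\F_2)$ sends $k$ group elements of length $O(\log k)$ to elements that have correlation $\varepsilon$ with the $k$ generators of $\F_k$. Then $\varepsilon\leq k^{-1/p}$, up to logarithmic factors (Proposition \ref{prp:upper}). The task is to achieve a correlation of almost $k^{-1/q}$ for the images of these elements under $\beta$, although nothing is known about their Fourier expansions.

This is done in two steps. First, we construct $\ell^q$-representations of $\Gamma$ adapted to $k$ elements of the form $\eta_i\eta_{-i}^*$, where the $\eta_i$ are functions on an annulus in $\Gamma$ and there is only bounded cancellation in the products (Theorem \ref{thm:construction}). Second, we show that exponentially many words of length $O(L)$ in $\F_2$ have images that correlate with such products (Theorem \ref{thm:correlation}). This correlation may be exponentially small in $L$, but the rate of decay can be made as small as we like, and this suffices.

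Several ingredients are classical. The upper bound combines the estimates of Haagerup \cite{Haa} and Okayasu \cite{Oka} with Wassermann's use of finite quotients of free groups \cite{Was}. The model for our construction is Haagerup's positive definite function $w\mapsto\varepsilon^{|w|}$ on a free subgroup, together with the related constructions in \cite{PS}, \cite{Boz} and \cite{Boc}. The new feature is that the elements $\eta_i\eta_{-i}^*$ need not be group elements, nor free, nor unitary.

For groups with property (T) that contain $\F_2$, such as $\mathrm{SL}(n,\mathbb{Z})$ with $n\geq3$, we obtain a partial result: the algebras $\Cl{p}(\Gamma)$ fall into continuum many isomorphism classes (Theorem \ref{thm:T}).

Section \ref{sec:preliminaries} fixes notation and collects the facts on hyperbolic groups that we use. The upper bound is proved in Section \ref{sec:algebras}, and the two steps just described are carried out in Sections \ref{sec:construction} and \ref{sec:correlation}. The main results are deduced in Section \ref{sec:proofs}.

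\section{Preliminaries} \label{sec:preliminaries}

\subsection{Group algebras}
All groups are discrete, and $e$ denotes the neutral element. We regard $\C[\Gamma]$ both as a ${}^*$-algebra under convolution and as a subspace of $\ell^2(\Gamma)$. We write $\lambda$ for the left regular representation and $\tau$ for the canonical trace, on any completion of $\C[\Gamma]$ lying over $C^*_r(\Gamma)$ and on the group von Neumann algebra $L(\Gamma)$. For an element $x$ of one of these algebras, put $\widehat{x}=\lambda(x)\delta_e\in\ell^2(\Gamma)$. Then $\langle\widehat{x},\widehat{y}\rangle=\tau(y^*x)$ and $\|x\|_2:=\|\widehat{x}\|_2\leq\|x\|$.

The free generators of $\F_k$ are denoted by $s_1,\ldots,s_k$, and we put $s_{-i}=s_i^{-1}$.

A family $(\eta_i)$ in a Hilbert space is called a \emph{Bessel family} if $\sum_i|\langle\xi,\eta_i\rangle|^2\leq\|\xi\|^2$ for every vector $\xi$. An orthogonal family in the unit ball is a Bessel family, and so is its image under a contraction. A Bessel family in a space of dimension $d$ satisfies $\sum_i\|\eta_i\|^2\leq d$.

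\subsection{Hyperbolic groups} \label{subsec:hyperbolic}
Let $\Gamma$ be a hyperbolic group with word length $|\cdot|$, metric $d(x,y)=|x^{-1}y|$ and spheres $S_n=\{g\mid |g|=n\}$. The Gromov product is $(x|y)_w=\frac12(d(x,w)+d(y,w)-d(x,y))$. We fix an integer $\delta\geq1$ such that
\begin{equation} \label{eq:fourpoint}
	(x|y)_w\geq\min\{(x|z)_w,(z|y)_w\}-\delta\qquad(x,y,z,w\in\Gamma).
\end{equation}
Every geodesic from $x$ to $y$ contains a vertex $z$ with
\begin{equation} \label{eq:near}
	d(w,z)\leq (x|y)_w+2\delta+1.
\end{equation}
To see this, choose $z$ on the geodesic such that $(x|z)_w$ and $(z|y)_w$ differ by at most $1$. Their sum is $(x|y)_w+d(w,z)$, so \eqref{eq:fourpoint} gives \eqref{eq:near}.

By \eqref{eq:near}, a point $x$ with $(e|y)_x\leq4\delta$ lies within distance $6\delta+1$ of a fixed geodesic from $e$ to $y$. Hence there is a constant $K\geq1$ such that
\begin{equation} \label{eq:count}
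	\#\{x\in\Gamma\mid (e|y)_x\leq4\delta,\ r\leq d(x,y)\leq r+2\delta\}\leq K
\end{equation}
for all $y\in\Gamma$ and $r\geq0$.

Hyperbolic groups have the rapid decay property \cite{Jol}, \cite{dlH}: there is a constant $\kappa_0$ such that
\begin{equation} \label{eq:rd}
	\|\lambda(f)\|\leq r^{\kappa_0}\|f\|_2
\end{equation}
whenever $f$ is supported in the ball of radius $r\geq2$. The same bound holds for convolution by $f$ on the right. We also use that a subgroup of a hyperbolic group is virtually cyclic or contains $\F_2$ (see \cite{GH}).

\subsection{Opposite pairs}
The following notion describes products with bounded cancellation.

\begin{dfn}
Let $\ell\geq0$ be an integer. A pair $(T_+,T_-)$ of subsets of $\Gamma$ is an \emph{opposite pair of level $\ell$} if
\begin{enumerate}[(i)]
	\item $\ell\leq|g|\leq\ell+2\delta$ for all $g\in T_+\cup T_-$,
	\item $(g^{-1}|h^{-1})_e\leq2\delta$ for all $g\in T_+$ and $h\in T_-$.
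\end{enumerate}
\end{dfn}

For a matrix $X$ indexed by $T_+\times T_-$, put
\[
	\mult(X)=\sum_{g,h}X(g,h)\,gh^{-1}\in\C[\Gamma].
\]
If $y=gh^{-1}$, then $(e|y)_g=(g^{-1}|h^{-1})_e\leq2\delta$ and $d(g,y)=|h|$. By \eqref{eq:count}, each $y$ therefore arises from at most $K$ pairs $(g,h)$, and so
\begin{equation} \label{eq:mult}
	\|\mult(X)\|_2\leq\sqrt{K}\,\|X\|_{\mathrm{HS}},
\end{equation}
where $\|\cdot\|_{\mathrm{HS}}$ is the Hilbert-Schmidt norm.

\section{The algebras $\Cl{p}(\Gamma)$} \label{sec:algebras}
In this section, we show how the exponent $p$ restricts the completely positive maps on $\Cl{p}(\F)$, for a free group $\F$.

\begin{dfn}
Let $\Gamma$ be a group and $p\in[2,\infty]$. A unitary representation $\pi$ of $\Gamma$ on $\Hi$ is an \emph{$\ell^p$-representation} if $g\mapsto\langle\pi(g)\xi,\xi'\rangle$ belongs to $\ell^p(\Gamma)$ for all $\xi,\xi'$ in some dense subspace $\Hi_0$ of $\Hi$. The algebra $\Cl{p}(\Gamma)$ is the completion of $\C[\Gamma]$ in the norm $\sup_\pi\|\pi(\cdot)\|$, where $\pi$ runs through the $\ell^p$-representations.
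\end{dfn}

\begin{lem} \label{lem:basic}
\mbox{}
\begin{enumerate}[(i)]
	\item An inclusion of groups $\Lambda<\Gamma$ induces a unital ${}^*$-homomorphism $\Cl{p}(\Lambda)\to\Cl{p}(\Gamma)$ that preserves $\tau$.
	\item Let $\psi\colon\Gamma\to\mathcal{B}(\Hi)$ be positive definite with $\psi(e)=1$. If $g\mapsto\|\psi(g)\xi\|$ belongs to $\ell^p(\Gamma)$ for every $\xi\in\Hi$, then $\psi$ extends to a unital completely positive map on $\Cl{p}(\Gamma)$.
\end{enumerate}
\end{lem}
\begin{proof}
The restriction of an $\ell^p$-representation to a subgroup is an $\ell^p$-representation, which gives (i). For (ii), let $\psi=W^*\pi(\cdot)W$ be the minimal dilation. The vectors $\pi(g)W\xi$ span a dense subspace, and their matrix coefficients are two-sided translates of the functions $\langle\psi(\cdot)\xi,\xi'\rangle$. Hence $\pi$ is an $\ell^p$-representation.
\end{proof}

For the rest of this section, $\F$ is a free group with the word length of a free basis, $p\in[2,\infty)$, and $\frac1p+\frac1{p'}=1$. The next lemma is a version with matrix coefficients of an inequality of Okayasu \cite{Oka}. Its proof is the spectral radius argument of \cite{CHH}.

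\begin{lem} \label{lem:norm}
Let $x=\sum_y b_y\otimes y\in M_N(\C)\otimes\C[\F]$, where $b_y=0$ for $|y|>L$. Then
\[
	\|x\|_{M_N(\Cl{p}(\F))}\leq(L+1)^2\Big(\sum_y\|b_y\|^{p'}\Big)^{1/p'}.
\]
\end{lem}
\begin{proof}
Let $R$ denote the right-hand side. If $f$ is supported in the ball of radius $L$, then $\|f*h\|_r\leq(L+1)^2\|f\|_r\|h\|_r$ holds for $r=2$ by Haagerup's inequality \cite{Haa}, and trivially for $r=1$. By bilinear interpolation, it holds for $r=p'$.

The norms of the coefficients of a product are dominated by the convolution of the norms of the coefficients of the factors. Hence the norms of the coefficients of $(x^*x)^j$ form a function with $\ell^{p'}$-norm at most $R^{2j}$. Let $\pi$ be an $\ell^p$-representation, let $X=(\mathrm{id}\otimes\pi)(x)$, and let $\xi\in\C^N\otimes\Hi_0$. H\"older's inequality gives $\langle(X^*X)^j\xi,\xi\rangle\leq c_\xi R^{2j}$, with $c_\xi$ independent of $j$. So the spectral measure of $X^*X$ at $\xi$ is supported in $[0,R^2]$. Since these vectors $\xi$ are dense, $\|X\|\leq R$.
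\end{proof}

As observed in \cite{Oka}, this determines the traces.

\begin{lem} \label{lem:trace}
If $\F$ is non-abelian, every positive tracial functional $\chi$ on $\Cl{p}(\F)$ is a multiple of $\tau$.
\end{lem}
\begin{proof}
Let $y\neq e$. Its centralizer is cyclic, so for every $r$ we can find $k\geq 3^r/(4r+1)$ distinct conjugates of $y$ of length at most $|y|+2r$. Lemma \ref{lem:norm}, applied to their sum, gives $|\chi(y)|\leq\chi(1)(|y|+2r+1)^2k^{-1/p}$. Now let $r\to\infty$.
\end{proof}

\begin{prp} \label{prp:upper}
Let $y_1,\ldots,y_k\in\F$ be distinct elements of length at most $L$, and let $\Theta\colon\Cl{p}(\F)\to C^*(\F_k)$ be a completely positive contraction. Then
\[
	\frac1k\sum_{i=1}^k\big|\tau\big(\Theta(y_i)s_i^{-1}\big)\big|\leq(L+1)^2\,k^{-1/p}.
\]
\end{prp}
\begin{proof}
Let $\sigma$ be a unitary representation of $\F_k$ on $\C^N$, and let $\tr$ be the normalized trace on $M_N(\C)$. The functional $a\otimes b\mapsto\tr(a^{\mathrm{t}}b)$ is a state on $M_N(\C)\otimes M_N(\C)$. Compose it with $\mathrm{id}\otimes(\sigma\circ\Theta)$ and evaluate at $\sum_i c_i\overline{\sigma(s_i)}\otimes y_i$, with suitable scalars $c_i$ of modulus one. By Lemma \ref{lem:norm},
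\[
	\sum_{i=1}^k\big|\tr\sigma\big(\Theta(y_i)s_i^{-1}\big)\big|\leq(L+1)^2\,k^{1-1/p}.
\]
Since $\F_k$ is residually finite, $\tau$ is a pointwise limit on $C^*(\F_k)$ of states of the form $\tr\circ\,\sigma$.
\end{proof}

\section{On the $\ell^q$-representations of hyperbolic groups} \label{sec:construction}
From now on until the end of Section \ref{sec:correlation}, $\Gamma$ is a hyperbolic group, with $\delta$ and $K$ as in Section \ref{subsec:hyperbolic}. The purpose of this section is to prove the following counterpart of Proposition \ref{prp:upper}.

\begin{thm} \label{thm:construction}
There is a constant $\kappa$, depending only on $\Gamma$ and its word metric, with the following property. Let $(T_+,T_-)$ be an opposite pair of level $\ell\geq11\delta$, and let $(\eta_i)_{i=1}^k$ and $(\eta_{-i})_{i=1}^k$ be Bessel families in $\ell^2(T_+)$ and $\ell^2(T_-)$, respectively. Then for every $q\in[2,\infty)$, there is a unital completely positive map $\Theta\colon\Cl{q}(\Gamma)\to C^*(\F_k)$ such that
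\[
	\tau\big(\Theta(x)s_i^{-1}\big)=\ell^{-\kappa}\,k^{-1/q}\,\langle\widehat{x},\eta_i\eta_{-i}^*\rangle
\]
for all $x\in\Cl{q}(\Gamma)$ and $1\leq i\leq k$.
\end{thm}

We fix the data of the theorem and put $I=\{\pm1,\ldots,\pm k\}$. Let $A\colon\ell^2(\Gamma)\to\ell^2(\Gamma\times I)$ be given by $(Af)(\cdot,i)=f*\eta_i$. Its matrix is
\[
	A((x,i),y)=\eta_i(y^{-1}x).
\]
We decompose $AA^*=B+C$, where
\[
	B((x,i),(x',j))=\begin{cases}AA^*((x,i),(x',j))&\text{if }i\neq j\text{ and }d(x,x')\geq11\delta,\\0&\text{otherwise.}\end{cases}
\]
The matrices $B$ and $C$ are self-adjoint, and $A$, $B$ and $C$ are invariant under left translations.

We also need an auxiliary projection, which depends on the base point $e$. For every $x\in\Gamma$, we choose a sign $\omega(x)\in\{+,-\}$ such that
\begin{equation} \label{eq:sign}
	(e|xg^{-1})_x=(x^{-1}|g^{-1})_e\leq3\delta\qquad\text{for all }g\in T_{\omega(x)}.
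\end{equation}
If both signs failed, \eqref{eq:fourpoint} would give $g\in T_+$ and $h\in T_-$ with $(g^{-1}|h^{-1})_e>2\delta$, so this choice is possible. Let $P$ be the orthogonal projection of $\ell^2(\Gamma\times I)$ onto the coordinates $(x,i)$ with $\sgn i=\omega(x)$.

Finally, for $x,x'\in\Gamma$ we write
\[
	x\prec x'\quad\text{if}\quad(e|x')_x\leq4\delta\ \text{ and }\ 11\delta\leq d(x,x')\leq3\ell.
\]
Since $|x'|=|x|+d(x,x')-2(e|x')_x$, the relation $x\prec x'$ implies $|x|<|x'|$.

\begin{lem} \label{lem:order}
Suppose that $\sgn i=\omega(x)$. If $A((x,i),y)\neq0$, then $x\prec y$. If $B((x,i),(x',j))\neq0$, then $x\prec x'$. In particular,
\[
	PA\delta_e=0\qquad\text{and}\qquad PBP=0.
\]
\end{lem}
\begin{proof}
If $A((x,i),y)\neq0$, then $y=xg^{-1}$ with $g\in T_{\omega(x)}$, and $x\prec y$ by \eqref{eq:sign}.

If $B((x,i),(x',j))\neq0$, there is $y\in\Gamma$ with $y^{-1}x\in T_{\omega(x)}$ and $y^{-1}x'\in T_+\cup T_-$. Hence $11\delta\leq d(x,x')\leq2\ell+4\delta\leq3\ell$, and
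\[
	(x'|y)_x\geq\tfrac12(11\delta-2\delta)>4\delta.
\]
By \eqref{eq:fourpoint} and \eqref{eq:sign}, we have $\min\{(e|x')_x,(x'|y)_x\}\leq(e|y)_x+\delta\leq4\delta$. So $(e|x')_x\leq4\delta$, and $x\prec x'$.

The last two identities follow because $x\prec e$ is impossible, and so is $x\prec x'\prec x$.
\end{proof}

We write $A(x,y)\in\ell^2(I)$ and $B(x,x')\in\mathcal{B}(\ell^2(I))$ for the blocks of $A$ and $B$.

\begin{lem} \label{lem:bounds}
We have $\|A(x,y)\|\leq\sqrt2$ and $\|B(x,x')\|\leq3$. Moreover, there is a constant $\kappa_1\geq1$, depending only on $\Gamma$ and its word metric, such that $M=\ell^{\kappa_1}$ satisfies
\[
	\|PA\|\leq M,\qquad\|C\|\leq M,\qquad\|A\|\leq M\sqrt{k},
\]
and such that for each $y$, there are at most $M$ points $x$ with $x\prec y$.
\end{lem}
\begin{proof}
Let $A_x\colon\ell^2(\Gamma)\to\ell^2(I)$ be the row of $A$ at $x$. The Bessel property gives $\|A_x\|\leq\sqrt2$. So the blocks $A_xA_{x'}^*$ of $AA^*$ have norm at most $2$. Their diagonal entries have modulus at most $1$, so their off-diagonal parts have norm at most $3$. This proves the first assertion.

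By \eqref{eq:rd}, right convolution by $\eta_i$ has norm at most $R=(2\ell)^{\kappa_0}$. Hence $\|A\|\leq R\sqrt{2k}$. The entries of $C$ with $i=j$ form an operator of norm at most $R^2$. For each $g$ with $|g|<11\delta$, the remaining entries in the blocks $(x,xg)$, with $x\in\Gamma$, form an operator of norm at most $3$. Thus $\|C\|\leq R^2+3\,\#\{g\mid |g|<11\delta\}$.

Next, the Bessel property, \eqref{eq:sign} and \eqref{eq:count} give
\[
	\|PAf\|^2\leq\sum_{x\in\Gamma}\ \sum_{g\in T_{\omega(x)}}|f(xg^{-1})|^2\leq K\|f\|^2.
\]
Finally, by \eqref{eq:count}, there are at most $3\ell K$ points $x$ with $x\prec y$. Since $\ell\geq11$, a fixed power of $\ell$ can serve as $M$.
\end{proof}

Represent $C^*(\F_k)$ faithfully and unitally on a Hilbert space $\Hi$, and let $A$, $B$, $C$ and $P$ act on $\Hi$-valued functions. Define a self-adjoint unitary $V$ on $\ell^2(\Gamma\times I,\Hi)$ by
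\[
	(Vw)(x,i)=s_i\,w(x,-i).
\]
Note that $V(1-P)=PV$. For $j\geq1$, put
\[
	\Phi_j=A^*V(BV)^{j-1}A.
\]
This operator on $\ell^2(\Gamma,\Hi)$ commutes with left translations, so its matrix has the form $\Phi_j(y,y')=\varphi_j(y^{-1}y')$. Since $B((x,i),(x',i))=0$, each $\varphi_j(g)$ is a linear combination of \emph{reduced} words of length $j$ in $\F_k$. For $j=1$, we have
\begin{equation} \label{eq:firstorder}
	\varphi_1(g)=\sum_{i\in I}\sum_{x\in\Gamma}\overline{\eta_i(x)}\,\eta_{-i}(g^{-1}x)\,s_i=\sum_{i\in I}\overline{(\eta_i\eta_{-i}^*)(g)}\,s_i.
\end{equation}

\begin{lem} \label{lem:lq}
We have $\varphi_j(g)=0$ if $|g|<j$. For every unit vector $\xi\in\Hi$ and every $q\in[2,\infty)$,
\[
	\Big(\sum_{g\in\Gamma}\|\varphi_j(g)\xi\|^q\Big)^{1/q}\leq\big(2M^2k^{1/q}\big)^j.
\]
\end{lem}
\begin{proof}
From $PA\delta_e=0$, $PBP=0$ and $V(1-P)=PV$, we obtain
\begin{equation} \label{eq:outgoing}
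	\Phi_j(\delta_e\otimes\xi)=A^*PV(BPV)^{j-1}A(\delta_e\otimes\xi).
\end{equation}
The value of this function at $y$ is $\varphi_j(y^{-1})\xi$. When we expand the right-hand side into blocks, Lemma \ref{lem:order} shows that only chains $x_1\prec x_2\prec\cdots\prec x_j\prec y$ contribute. There is no such chain if $|y|<j$, and there are at most $M^j$ of them in general. Hence
\[
	\sup_{g}\|\varphi_j(g)\xi\|\leq2\cdot3^{j-1}M^j\leq(2M^2)^j.
\]
On the other hand, $\|BP\|\leq\|A\|\|A^*P\|+\|C\|\leq2M^2\sqrt{k}$, so \eqref{eq:outgoing} gives
\[
	\Big(\sum_g\|\varphi_j(g)\xi\|^2\Big)^{1/2}\leq M\,(2M^2\sqrt{k})^{j-1}\,M\sqrt{k}\leq(2M^2\sqrt{k})^j.
\]
Now use the inequality $\|\cdot\|_q\leq\|\cdot\|_2^{2/q}\|\cdot\|_\infty^{1-2/q}$.
\end{proof}

\begin{lem} \label{lem:positive}
For $0<\varepsilon\leq(4M^2)^{-1}$, the function
\[
	\psi=\delta_e\cdot1+\sum_{j\geq1}\varepsilon^j\varphi_j\colon\Gamma\to\C[\F_k]\subset\mathcal{B}(\Hi)
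\]
is positive definite, and $\psi(e)=1$.
\end{lem}

The point of this lemma is that the bound on $\varepsilon$ does not depend on $k$. The series $\sum_j\varepsilon^j\Phi_j$ need not converge in norm.

\begin{proof}
By Lemma \ref{lem:lq}, the sum is finite at every point, and $\psi(e)=1$.

In the product $V(BV)^{j-1}$, replace each factor $V$ by $VP+PV$ and expand. Since $(VP)B(PV)=0$, a term can only be non-zero if all its factors $PV$ stand to the left of all its factors $VP$. With $W_a=VP(BVP)^{a-1}$, this means that
\begin{equation} \label{eq:triangular}
	V(BV)^{j-1}=W_j+W_j^*+\sum_{a+b=j,\ a,b\geq1}W_b^*BW_a.
\end{equation}

Let $f\colon\Gamma\to\Hi$ be finitely supported. By Lemma \ref{lem:order}, $PB$ maps functions supported on $\{(x,i)\mid |x|\leq r\}$ to functions supported on $\{(x,i)\mid |x|\leq r-1\}$, whereas $V$ does not change $x$. Hence $W_aAf=0$ for large $a$, and we may define
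\[
	v=\sum_{a\geq1}\varepsilon^aW_aAf,\qquad F=f+A^*v.
\]
By \eqref{eq:triangular} and $B=AA^*-C$,
\begin{align*}
	\sum_{y,y'}\langle\psi(y^{-1}y')f(y'),f(y)\rangle&=\|f\|^2+2\,\mathrm{Re}\,\langle v,Af\rangle+\langle Bv,v\rangle\\
	&=\|F\|^2-\langle Cv,v\rangle.
\end{align*}
Furthermore,
\[
	v=\varepsilon VP(Af+Bv)=\varepsilon V(PAF-PCv).
\]
So $\|v\|\leq\varepsilon M(\|F\|+\|v\|)$, and hence $\|v\|\leq2\varepsilon M\|F\|$. It follows that $\langle Cv,v\rangle\leq4\varepsilon^2M^3\|F\|^2\leq\|F\|^2$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:construction}]
Put $\kappa=2\kappa_1+1$ and $\varepsilon=\ell^{-\kappa}k^{-1/q}$, so that $\varepsilon\leq(4M^2)^{-1}k^{-1/q}$. The function $\psi$ of Lemma \ref{lem:positive} is positive definite, and $\|\psi(\cdot)\xi\|\in\ell^q(\Gamma)$ for all $\xi\in\Hi$ by Lemma \ref{lem:lq}. By Lemma \ref{lem:basic}, it extends to a unital completely positive map $\Theta$ on $\Cl{q}(\Gamma)$, with values in $C^*(\F_k)$.

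Since $\varphi_j(g)$ involves only reduced words of length $j$, only $\varphi_1$ contributes to $\tau(\psi(g)s_i^{-1})$. The asserted formula now follows from \eqref{eq:firstorder} for $x\in\C[\Gamma]$, and by continuity for all $x$.
\end{proof}

\section{Free groups of unitaries in $C^*_r(\Gamma)$} \label{sec:correlation}
We now produce the data for Theorem \ref{thm:construction} from an arbitrary copy of $\F_2$ consisting of orthogonal unitaries in a corner of $C^*_r(\Gamma)$.

\begin{thm} \label{thm:correlation}
Let $(u_y)_{y\in\F_2}$ be elements of $C^*_r(\Gamma)$ such that
\[
	u_yu_z=u_{yz},\qquad u_y^*=u_{y^{-1}},\qquad\tau(u_e)>0,\qquad\tau(u_y)=0\ \text{ for }y\neq e.
\]
Let $\theta\in(0,1)$ satisfy $\theta^{35}>\frac34$. Then there is a constant $D$ such that for every sufficiently large integer $L$, there exist
\begin{enumerate}[(i)]
	\item an integer $k\geq(\frac43\theta^{13})^L$ and distinct elements $y_1,\ldots,y_k\in\F_2$ of length at most $4L$,
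	\item an opposite pair $(T_+,T_-)$ of level $\ell$, with $11\delta\leq\ell\leq DL$,
	\item Bessel families $(\eta_i)_{i=1}^k$ in $\ell^2(T_+)$ and $(\eta_{-i})_{i=1}^k$ in $\ell^2(T_-)$,
\end{enumerate}
such that $|\langle\widehat{u}_{y_i},\eta_i\eta_{-i}^*\rangle|\geq\theta^{11L}$ for $1\leq i\leq k$.
\end{thm}

The proof uses the decomposition of a product according to the amount of cancellation, which is familiar from proofs of \eqref{eq:rd}. We refine it by means of Cannon's finiteness argument for cone types \cite{Can}.

\begin{lem} \label{lem:decomposition}
There is a constant $K_1$ such that for every $n\geq0$, we can write
\begin{equation} \label{eq:decomposition}
	\zeta\zeta'^*=\sum_{\nu}\mult\big(Z_\nu^+(\zeta)Z_\nu^-(\zeta')^*\big)\qquad(\zeta,\zeta'\in\ell^2(S_n)),
\end{equation}
with at most $K_1(n+1)$ terms. Here, to each $\nu$ belong an opposite pair $(T_+,T_-)$ of some level $\ell\leq n$ and linear maps $Z_\nu^\pm$ from $\ell^2(S_n)$ to the matrices indexed by $T_\pm\times S_{n-\ell}$, such that $\|Z_\nu^\pm(\zeta)\|_{\mathrm{HS}}\leq\sqrt{K}\|\zeta\|_2$.
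\end{lem}
\begin{proof}
Fix a geodesic word for every element of $S_n$. Let $0\leq\ell\leq n$ and $t=n-\ell$. For $a\in S_n$, let $v(a)\in S_t$ be the product of the last $t$ letters of $a$. Put
\[
	\Omega=\{g\in\Gamma\mid\ell\leq|g|\leq\ell+2\delta\},\qquad R_\ell=\big\{(g,h)\in\Omega^2\mid\lceil\tfrac12|gh^{-1}|\rceil=\ell,\ |g|=\ell\big\}.
\]
For $g,h\in\Omega$ and $v\in S_t$, define
\[
	Z^+(\zeta)(g,v)=\begin{cases}\zeta(gv)&\text{if }gv\in S_n\text{ and }v=v(gv),\\0&\text{otherwise,}\end{cases}\qquad Z^-(\zeta)(h,v)=\zeta(hv).
\]
Clearly $\|Z^+(\zeta)\|_{\mathrm{HS}}=\|\zeta\|_2$. If $b=hv\in S_n$, then $(e|b)_h\leq\delta$ and $d(h,b)=t$. So \eqref{eq:count} gives $\|Z^-(\zeta)\|_{\mathrm{HS}}\leq\sqrt K\|\zeta\|_2$.

Let $a,b\in S_n$ satisfy $\lceil\frac12|ab^{-1}|\rceil=\ell$, and let $v=v(a)$. Then $(a^{-1}|b^{-1})_e\geq t$ and $(a^{-1}|v^{-1})_e=t$. Hence $(b^{-1}|v^{-1})_e\geq t-\delta$, which means that $bv^{-1}\in\Omega$. Therefore, $(a,b)\mapsto(av^{-1},bv^{-1},v)$ identifies such pairs with the triples $(g,h,v)\in R_\ell\times S_t$ for which $gv,hv\in S_n$ and $v=v(gv)$. The contribution of these pairs to $\zeta\zeta'^*=\sum_{a,b}\zeta(a)\overline{\zeta'(b)}\,ab^{-1}$ is thus
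\[
	\sum_{(g,h)\in R_\ell}\big(Z^+(\zeta)Z^-(\zeta')^*\big)(g,h)\,gh^{-1}.
\]

For $(g,h)\in R_\ell$, we have $(g^{-1}|h^{-1})_e\leq\delta+\frac12\leq2\delta$. So every rectangle $T_+\times T_-\subset R_\ell$ is an opposite pair. It remains to partition $R_\ell$ into a bounded number of rectangles, since we can then restrict $Z^\pm$ to the rows in $T_\pm$.

Put $\rho=6\delta+1$. If $\ell<\rho$, we use singletons. Otherwise, define the \emph{type} of $g\in\Omega$ to be the function $x\mapsto|gx|-\ell$ on the ball of radius $\rho$. The number of types is bounded independently of $\ell$. Let $(g,h)\in R_\ell$, and let $g_1,h_1\in\Omega$ have the same types as $g$ and $h$, respectively. Then $|g_1|=|g|$. Evaluating the types at the point of length $\rho$ on a geodesic from $e$ to $g^{-1}$, we find that $(g^{-1}|g_1^{-1})_e\geq\rho$. Similarly, $(h^{-1}|h_1^{-1})_e\geq\rho$. Two applications of \eqref{eq:fourpoint} now give $(g_1^{-1}|h_1^{-1})_e\leq4\delta$. By \eqref{eq:near}, the geodesics from $g^{-1}$ to $h^{-1}$ and from $g_1^{-1}$ to $h_1^{-1}$ meet the ball of radius $\rho$, so
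\[
	|gh^{-1}|=\min_{|x|\leq\rho}(|gx|+|hx|)=\min_{|x|\leq\rho}(|g_1x|+|h_1x|)=|g_1h_1^{-1}|.
\]
Hence $(g_1,h_1)\in R_\ell$, and $R_\ell$ is a union of products of type classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:correlation}]
The vectors $\widehat{u}_y$ are orthogonal and have norm at most one. We write $\alpha=\theta^L$ and assume throughout that $L$ is large.

\smallskip\noindent
\emph{Step 1: Many $\widehat{u}_y$ have mass at least $\alpha$ on one sphere of radius $O(L)$.}
The elements $\widetilde{u}_y=u_y+1-u_e$ form a unitary representation of $\F_2$. For any homomorphism $y\mapsto v_y$ from $\F_2$ to the unitary group of $L(\Gamma)$, the function
\[
	\varphi(y)=\langle\widehat{u}_y,\widehat{v}_y\rangle=\tau(u_yv_y^*)
\]
is positive definite. Indeed, it is the matrix coefficient at the vector $u_e$ of the unitary representation $x\mapsto\widetilde{u}_yxv_y^*$ on $L^2(L(\Gamma),\tau)$.

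Write $\widetilde{u}_{s_j}=\exp(\mathrm{i}a_j)$, for $j=1,2$, with $a_j\in L(\Gamma)$ self-adjoint. Since $\F_2$ is free, we can define a homomorphism by $v_{s_j}=\exp(\mathrm{i}h_j)$, for arbitrary self-adjoint $h_1,h_2\in\C[\Gamma]$. By Duhamel's formula, $\|\widetilde{u}_{s_j}-v_{s_j}\|_2\leq\|a_j-h_j\|_2$, which can be made arbitrarily small. Let $\mu$ be the uniform probability measure on $\{s_1^{\pm1},s_2^{\pm1}\}$. We fix $h_1$ and $h_2$, independently of $L$, such that $\sum_y\mu(y)\varphi(y)\geq\theta^{1/8}\varphi(e)$. The measure $\mu$ acts as a self-adjoint operator in the representation above, so the spectral theorem and Jensen's inequality give
\begin{equation} \label{eq:jensen}
	\sum_y\mu^{*2L}(y)\varphi(y)\geq\alpha^{1/4}\,\tau(u_e).
\end{equation}

Let $c\geq1$ be an integer such that $h_1$ and $h_2$ have operator norm at most $c$ and are supported in the ball of radius $c$. If $|y|\leq2L$, then $v_y$ is a product of at most $2L$ factors $\exp(\pm\mathrm{i}h_j)$. In the power series expansion of this product, the part of total degree $r$ is supported in the ball of radius $cr$. Its norm is at most $(2cL)^r/r!$, which is at most $2^{-r}$ for $r>12cL$. Put $D=12c^2$. Then the part of $\widehat{v}_y$ outside the ball of radius $DL$ has norm at most $2^{-L}$. Writing $P_n$ for the projection onto $\ell^2(S_n)$, we obtain
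\[
	|\varphi(y)|\leq2^{-L}+\sum_{n\leq DL}\|P_n\widehat{u}_y\|_2.
\]
By \eqref{eq:jensen}, there is therefore an $n\leq DL$ with $\sum_y\mu^{*2L}(y)\|P_n\widehat{u}_y\|_2\geq2\alpha^{1/2}$. Put
\[
	\zeta_y=P_n\widehat{u}_y,\qquad Y=\{y\in\F_2\mid |y|\leq2L,\ \|\zeta_y\|_2^2\geq\alpha\}.
\]
Then $\mu^{*2L}(Y)\geq\alpha^{1/2}\geq\alpha$. By Kesten's formula $\|\lambda(\mu)\|=\sqrt3/2$, we have $\mu^{*2L}(y)\leq(\frac34)^L$ for all $y$. Hence
\begin{equation} \label{eq:size}
	\#Y\geq\alpha\,(\tfrac43)^L.
\end{equation}

\smallskip\noindent
\emph{Step 2: The correlation passes to products.}
Let $\E$ denote the average over $y$ and $z$, chosen independently and uniformly in $Y$. Put $T=\E\,\zeta_y^*u_y\in C^*_r(\Gamma)$. Then $\tau(T)=\E\|\zeta_y\|_2^2\geq\alpha$, and so
\[
	\E\,\langle\widehat{u}_{yz^{-1}},\zeta_y\zeta_z^*\rangle=\E\,\tau(\zeta_y^*u_y\,u_z^*\zeta_z)=\tau(TT^*)\geq|\tau(T)|^2\geq\alpha^2.
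\]
The decomposition \eqref{eq:decomposition} has $O(L)$ terms. Hence there is a $\nu$ such that the matrices $Z_y^\pm=Z_\nu^\pm(\zeta_y)$ satisfy
\begin{equation} \label{eq:piece}
	\big|\E\,\big\langle\widehat{u}_{yz^{-1}},\mult\big(Z_y^+(Z_z^-)^*\big)\big\rangle\big|\geq2\alpha^3.
\end{equation}
Let $(T_+,T_-)$ be the corresponding opposite pair and $\ell\leq DL$ its level.

\smallskip\noindent
\emph{Step 3: Reduction to matrices of rank one.}
The positive operators $R^\pm=\E\,(Z_y^\pm)^*Z_y^\pm$ on $\ell^2(S_{n-\ell})$ have trace at most $K$. Let $Q$ be the spectral projection of $R^+$ for the interval $[0,\alpha^7]$. By independence,
\[
	\E\,\|Z_y^+Q(Z_z^-)^*\|_{\mathrm{HS}}^2=\Tr(QR^+QR^-)\leq K\alpha^7.
\]
In view of \eqref{eq:mult}, inserting $1-Q$ between the two matrices in \eqref{eq:piece} changes the average by at most $K\alpha^{7/2}\leq\alpha^3$. The rank of $1-Q$ is at most $K\alpha^{-7}$. Writing $1-Q$ as a sum of projections of rank one, we find a unit vector $w\in\ell^2(S_{n-\ell})$ such that the functions
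\[
	\eta_y^\pm=K^{-1/2}Z_y^\pm w\in\ell^2(T_\pm)
\]
satisfy
\begin{equation} \label{eq:rankone}
	\E\,\big|\langle\widehat{u}_{yz^{-1}},\eta_y^+(\eta_z^-)^*\rangle\big|\geq K^{-2}\alpha^{10}\geq2\alpha^{11}.
\end{equation}
Both $(\eta_y^+)_{y\in Y}$ and $(\eta_y^-)_{y\in Y}$ are Bessel families, being images of $(\widehat{u}_y)_{y\in Y}$ under linear contractions.

\smallskip\noindent
\emph{Step 4: Selection of the elements.}
Call $(y,z)\in Y^2$ good if $|\langle\widehat{u}_{yz^{-1}},\eta_y^+(\eta_z^-)^*\rangle|\geq\alpha^{11}$. By \eqref{eq:mult}, these inner products have modulus at most $\sqrt{K}$. So \eqref{eq:rankone} shows that there are at least $\alpha^{11}(\#Y)^2/\sqrt{K}$ good pairs.

Choose a maximal list of good pairs $(z_1,z_1'),\ldots,(z_k,z_k')$ such that the $z_i$ are distinct, the $z_i'$ are distinct, and the elements $y_i=z_i(z_i')^{-1}$ are distinct. Each pair in the list rules out at most $3\,\#Y$ pairs. By \eqref{eq:size},
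\[
	k\geq\frac{\alpha^{11}\,\#Y}{3\sqrt{K}}\geq\alpha^{13}(\tfrac43)^L.
\]
Put $\eta_i=\eta^+_{z_i}$ and $\eta_{-i}=\eta^-_{z_i'}$. It only remains to check that $\ell\geq11\delta$. By \eqref{eq:mult}, we have $\|\eta_i\|_2\geq\alpha^{11}/\sqrt K$. So the Bessel property gives
\[
	\#T_+\geq\sum_{i=1}^k\|\eta_i\|_2^2\geq K^{-1}(\tfrac43\theta^{35})^L.
\]
The right-hand side tends to infinity with $L$, and hence so does $\ell$.
\end{proof}

\section{Distinguishing the algebras} \label{sec:proofs}
We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:hom}]
Suppose that the composition is not zero. Since $\tau$ is faithful on $C^*_r(\Gamma)$, we then have $(\Tr\otimes\tau)(\beta(1))>0$. By Lemma \ref{lem:basic}, we may assume that $\Lambda=\F_2$ and that $\Gamma$ is hyperbolic. After composing with a canonical quotient map, we may also assume that $q<\infty$.

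Next, we reduce to $m=1$. Choose a finite group $G$ such that $M_m(\C)$ is a direct summand of $\C[G]$, for instance the symmetric group on $m+1$ letters. We obtain a ${}^*$-homomorphism $M_m(\Cl{q}(\Gamma))\to\Cl{q}(\Gamma\times G)$, under which $\tau$ pulls back to a positive multiple of $\Tr\otimes\tau$. The group $\Gamma\times G$ is again hyperbolic.

So we are given $\beta\colon\Cl{p}(\F_2)\to\Cl{q}(\Gamma)$ with $\tau(\beta(1))>0$. Lemma \ref{lem:trace}, applied to $\tau\circ\beta$, shows that the elements $u_y=\lambda(\beta(y))$ satisfy the hypotheses of Theorem \ref{thm:correlation}. Fix $\theta$ as in that theorem. For large $L$, take the data that it provides, and let $\Theta\colon\Cl{q}(\Gamma)\to C^*(\F_k)$ be the map given by Theorem \ref{thm:construction}. Then
\[
	\big|\tau\big(\Theta(\beta(y_i))s_i^{-1}\big)\big|\geq(DL)^{-\kappa}\,k^{-1/q}\,\theta^{11L}\qquad(1\leq i\leq k).
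\]
Proposition \ref{prp:upper}, applied to $\Theta\circ\beta$, now yields
\[
	\big(\tfrac43\theta^{13}\big)^{L(1/p-1/q)}\leq k^{1/p-1/q}\leq(4L+1)^2(DL)^{\kappa}\,\theta^{-11L}.
\]
We take $L$-th roots, let $L\to\infty$, and then let $\theta\to1$. This gives $(\frac43)^{1/p-1/q}\leq1$, which contradicts $p<q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Both groups contain $\F_2$, so by symmetry it suffices to rule out $p<q$. Let $\mathcal{K}$ denote the compact operators. An isomorphism from $\Cl{p}(\Gamma_1)\otimes\mathcal{K}$ to $\Cl{q}(\Gamma_2)\otimes\mathcal{K}$ maps $1\otimes e_{11}$ to a full projection. This projection is Murray-von Neumann equivalent to a projection in $M_m(\Cl{q}(\Gamma_2))$, for some $m$. We thus obtain a ${}^*$-homomorphism $\beta\colon\Cl{p}(\Gamma_1)\to M_m(\Cl{q}(\Gamma_2))$ such that $\beta(1)$ lies in no proper closed ideal. For $p<q$, this contradicts Theorem \ref{thm:hom}.
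\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:free}]
If $p\geq q$, an embedding $\F_m<\F_n$ gives unital ${}^*$-homomorphisms $\Cl{p}(\F_m)\to\Cl{p}(\F_n)\to\Cl{q}(\F_n)$. If $p<q$, there is no unital ${}^*$-homomorphism by Theorem \ref{thm:hom}.

Suppose that the algebras are isomorphic, so that $p=q$. If $p=\infty$, their character spaces $\mathbb{T}^m$ and $\mathbb{T}^n$ are homeomorphic, and $m=n$. If $p<\infty$, the isomorphism preserves $\tau$ by Lemma \ref{lem:trace}, so it descends to an isomorphism $C^*_r(\F_m)\cong C^*_r(\F_n)$. By the theorem of Pimsner and Voiculescu \cite{PV}, the group $K_1(C^*_r(\F_m))$ is free abelian of rank $m$. Hence $m=n$.
\end{proof}

\begin{rem} \label{rem:plus}
Let $\Cl{p+}(\Gamma)$ be the completion defined by the representations that are $\ell^r$-representations for all $r>p$. For $p<r$, there are canonical surjections $\Cl{r}(\Gamma)\twoheadrightarrow\Cl{p+}(\Gamma)\twoheadrightarrow\Cl{p}(\Gamma)$. If $p<r<q$, a ${}^*$-homomorphism from $\Cl{p+}(\Lambda)$ to $M_m(\Cl{q+}(\Gamma))$ therefore induces one from $\Cl{r}(\Lambda)$ to $M_m(\Cl{q}(\Gamma))$. So Theorems \ref{thm:main} and \ref{thm:hom} hold for these algebras as well.
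\end{rem}

We do not know whether the algebras $\Cl{p}(\Gamma)$ are pairwise non-isomorphic for every group $\Gamma$ containing $\F_2$. For groups with property (T), Proposition \ref{prp:upper} gives a weaker conclusion, by a separability argument of the kind used in \cite{Oza}.

\begin{thm} \label{thm:T}
Let $\Gamma$ be a discrete group with property (T) that contains $\F_2$. Then any given $C^*$-algebra is isomorphic to $\Cl{p}(\Gamma)$ for at most countably many $p$. In particular, these algebras fall into continuum many isomorphism classes.
\end{thm}
\begin{proof}
By property (T), the group $\Gamma$ is countable, and there are a finite set $S\subset\Gamma$ and a number $\gamma>0$ with the following property: a normalized positive definite function $\varphi$ with $|\varphi-1|<\gamma$ on $S$ satisfies $|\varphi-1|\leq\frac12$ on $\Gamma$ (see \cite[Section 1.1]{BHV}).

Suppose that there are isomorphisms $\beta_p\colon\Cl{p}(\Gamma)\to\mathcal{A}$ for uncountably many $p$. Since $\mathcal{A}$ is separable, there are $p<q<\infty$ with $\|\beta_p(g)-\beta_q(g)\|<\gamma$ for all $g\in S$. Put $\beta=\beta_q^{-1}\circ\beta_p$. The function $g\mapsto\tau(\beta(g)g^{-1})$ is positive definite, so it has modulus at least $\frac12$ everywhere.

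Let $k\geq2$, identify $\F_k$ with a subgroup of $\Gamma$, and put $\varepsilon=(2k)^{-1/q}$. Define $\psi\colon\Gamma\to C^*(\F_k)$ by $\psi(w)=\varepsilon^{|w|}w$ for $w\in\F_k$, where $|w|$ is the word length in $\F_k$, and by $\psi=0$ elsewhere. This function is positive definite by \cite{Haa}, and $\|\psi(\cdot)\|\in\ell^q(\Gamma)$. So it extends to a unital completely positive map $\Theta$ on $\Cl{q}(\Gamma)$, and
\[
	\big|\tau\big(\Theta(\beta(s_i))s_i^{-1}\big)\big|=\varepsilon\,\big|\tau\big(\beta(s_i)s_i^{-1}\big)\big|\geq\tfrac12(2k)^{-1/q}.
\]
We apply Proposition \ref{prp:upper}, with $\F=\F_k$ and $L=1$, to the composition of $\Theta\circ\beta$ with the map $\Cl{p}(\F_k)\to\Cl{p}(\Gamma)$. This gives $\frac12(2k)^{-1/q}\leq4k^{-1/p}$, which fails for large $k$.
\end{proof}

\begin{thebibliography}{KSSS26}

\bibitem[BHV08]{BHV}
B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, Cambridge, 2008.

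\bibitem[Boc91]{Boc}
F.~Boca, \emph{Free products of completely positive maps and spectral sets}, J.~Funct.~Anal.~\textbf{97} (1991), 251--263.

\bibitem[Bo\.z89]{Boz}
M.~Bo\.zejko, \emph{Positive-definite kernels, length functions on groups and a noncommutative von Neumann inequality}, Studia Math.~\textbf{95} (1989), 107--118.

\bibitem[BG13]{BG}
N.P.~Brown and E.P.~Guentner, \emph{New $C^*$-completions of discrete groups and related spaces}, Bull.~Lond.~Math.~Soc.~\textbf{45} (2013), 1181--1193.

\bibitem[BEW18]{BEW}
A.~Buss, S.~Echterhoff and R.~Willett, \emph{Exotic crossed products and the Baum-Connes conjecture}, J.~Reine Angew.~Math.~\textbf{740} (2018), 111--159.

\bibitem[Can84]{Can}
J.W.~Cannon, \emph{The combinatorial structure of cocompact discrete hyperbolic groups}, Geom.~Dedicata \textbf{16} (1984), 123--148.

\bibitem[CHH88]{CHH}
M.~Cowling, U.~Haagerup and R.~Howe, \emph{Almost $L^2$ matrix coefficients}, J.~Reine Angew.~Math.~\textbf{387} (1988), 97--110.

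\bibitem[GM23]{GM}
M.~Gerasimova and N.~Monod, \emph{A family of exotic group $C^*$-algebras}, arXiv:2305.01990.

\bibitem[GH90]{GH}
\'E.~Ghys and P.~de la Harpe (eds.), \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, Boston, 1990.

\bibitem[Haa79]{Haa}
U.~Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent.~Math.~\textbf{50} (1979), 279--293.

\bibitem[dlH88]{dlH}
P.~de la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C.~R.~Acad.~Sci.~Paris S\'er.~I Math.~\textbf{307} (1988), 771--774.

\bibitem[Jol90]{Jol}
P.~Jolissaint, \emph{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans.~Amer.~Math.~Soc.~\textbf{317} (1990), 167--196.

\bibitem[KSSS26]{KSSS}
J.~Krajczok, E.~Samei, T.~Siebenand and A.~Skalski, \emph{Crossed product functors associated to $\ell^p$-pseudofunctions}, arXiv:2604.26345.

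\bibitem[dLS21]{dLS}
T.~de Laat and T.~Siebenand, \emph{Exotic group $C^*$-algebras of simple Lie groups with real rank one}, Ann.~Inst.~Fourier (Grenoble) \textbf{71} (2021), 2117--2136.

\bibitem[Oka14]{Oka}
R.~Okayasu, \emph{Free group $C^*$-algebras associated with $\ell_p$}, Internat.~J.~Math.~\textbf{25} (2014), 1450065.

\bibitem[Oza04]{Oza}
N.~Ozawa, \emph{There is no separable universal $\mathrm{II}_1$-factor}, Proc.~Amer.~Math.~Soc.~\textbf{132} (2004), 487--490.

\bibitem[PRS26]{PRS}
V.I.~Paulsen, M.~Rahaman and E.~Samei, \emph{Amenable traces and the joint numerical radius}, arXiv:2606.18369.

\bibitem[PV82]{PV}
M.~Pimsner and D.~Voiculescu, \emph{$K$-groups of reduced crossed products by free groups}, J.~Operator Theory \textbf{8} (1982), 131--156.

\bibitem[PS86]{PS}
T.~Pytlik and R.~Szwarc, \emph{An analytic family of uniformly bounded representations of free groups}, Acta Math.~\textbf{157} (1986), 287--309.

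\bibitem[RW16]{RW}
Z.-J.~Ruan and M.~Wiersma, \emph{On exotic group $C^*$-algebras}, J.~Funct.~Anal.~\textbf{271} (2016), 437--453.

\bibitem[SW18]{SW}
E.~Samei and M.~Wiersma, \emph{Exotic $C^*$-algebras of geometric groups}, arXiv:1809.07007.

\bibitem[Was76]{Was}
S.~Wassermann, \emph{On tensor products of certain group $C^*$-algebras}, J.~Funct.~Anal.~\textbf{23} (1976), 239--254.

\bibitem[Wie16]{Wie}
M.~Wiersma, \emph{Constructions of exotic group $C^*$-algebras}, Illinois J.~Math.~\textbf{60} (2016), 655--667.

\end{thebibliography}
\end{document}
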